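# The secret-key capacity is not additive

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study secret-key agreement with unlimited interactive public discussion. For every $\varepsilon>0$ we construct two finite classical sources such that the first has key capacity zero, the second has key capacity at most $\varepsilon$, and the two together have key capacity at least $1/\varepsilon$. The same holds for wiretap channels with public discussion. Thus bipartite bound information can be activated, and no additive formula gives the key capacity in general. We also show that the Gohari–Anantharam upper bound can be arbitrarily large when the capacity is zero. This disproves a conjectured characterization of the sources with zero capacity. The proofs rest on two new converse theorems, one using positive semidefinite matrices and one using rank over an arbitrary field.

## 1. Introduction

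In the *source model* of Maurer [1] and Ahlswede and Csiszár [2], Alice, Bob and Eve observe i.i.d. copies of $X$, $Y$ and $Z$ with joint law $P$. Alice and Bob talk over an authenticated public channel and try to agree on a key hidden from Eve. The best rate is the key capacity $S(P)$. In the *channel model*, Alice instead chooses the inputs of a memoryless channel $W(y,z|x)$, and the best rate is $C(W)$.

When $Y$ and $Z$ are conditionally independent given $X$, one has $C(W)=\max_{P_X} I(X;Y|Z)$ [1,2]. Wong, Bloch and Shea [3] extended this formula to continuous alphabets and evaluated it for fast-fading MIMO channels. The central problem of the subject is to understand $S$ and $C$ without such an assumption.

### Previous results

**Upper bounds.** The bound $S\le I(X;Y|Z)$ was improved to the intrinsic information by Maurer and Wolf [4], and further by Renner and Wolf [5]. The best known general upper bound (see [7,8]) is that of Gohari and Anantharam [6]:

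$$
S(P)\le \Psi(P):=\inf_J\Big\{I(X;Y|J)+\max_{UV-XY-ZJ}\big[I(U;J|V)-I(U;Z|V)\big]\Big\}. \tag{1}
$$

Abin and Gohari [8] conjectured that (1) is not always tight.

**Zero capacity.** Gohari, Günlü and Kramer [7] gave a multi-letter criterion for $S>0$. By (1), the following condition implies $S=0$.

> **(LN)** There is a variable $J$ such that $X$ and $Y$ are independent given $J$, and the channel $P_{Z|XY}$ is less noisy than $P_{J|XY}$.

Here "less noisy" means that $I(U;Z)\ge I(U;J)$ for every joint law of $U$ and the input $(X,Y)$. Refining a conjecture of [4], Abin and Gohari [8, Section 1] proposed that (LN) is also necessary for $S=0$.

Pauwels, Gisin and Renner [10] recently used (LN) to prove the existence of *bound information*, conjectured in [9]. This is a source with zero key capacity but positive intrinsic information. Related zero-key results for quantum key distribution appear in [11].

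**Additivity.** Write $P\otimes Q$ for the source consisting of independent samples of $P$ and $Q$. Clearly $S(P\otimes Q)\ge S(P)+S(Q)$. With three or more honest parties, the analogous inequality can be strict [12]. For two honest parties, Prettico and Acín [13] asked whether it can be strict and gave evidence that it can. Activation of bipartite bound information is listed as open in [10].

### New results

All alphabets are finite, and logarithms are to base 2.

**Theorem 1 (non-additivity).** *For every $\varepsilon>0$ there are sources $P,Q$ with*

$$
S(Q)=0,\qquad S(P)\le\varepsilon,\qquad S(P\otimes Q)\ge 1/\varepsilon .
$$

*There are also discrete memoryless wiretap channels $W_P,W_Q$ with*

$$
C(W_Q)=0,\qquad C(W_P)\le\varepsilon,\qquad C(W_P\otimes W_Q)\ge 1/\varepsilon .
$$

It follows that every upper bound on $S$ or $C$ that is subadditive under products is loose by arbitrarily large amounts. In particular, the formula of [1–3] has no additive extension to general channels.

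**Theorem 2.** *There are a source $Q_0$ with $|\mathcal X|=|\mathcal Y|=7$ and a constant $c>0$ such that, for all $m\ge1$,*

$$
S(Q_0^{\otimes m})=0\qquad\text{and}\qquad \Psi(Q_0^{\otimes m})\ge cm .
$$

*Hence (1) is not tight, and (LN) is not necessary for zero key capacity.*

The main tools are the following two converses.

**Theorem 3 (matrix criterion).** *Suppose there are real symmetric positive semidefinite matrices $A_x,B_y$ and real matrices $E_z$, all of the same size, such that*

$$
P(x,y)=\operatorname{tr}(A_xB_y)\ \text{ for all }x,y,\qquad A_xB_y=P(x,y)\,E_z\ \text{ whenever }P(x,y,z)>0. \tag{2}
$$

*Then $S(P)=0$.*

Condition (2) says that Eve knows the product $A_XB_Y$ up to scale. The matrices need not commute.

For the second converse, let $\mathbb F$ be any field and write $\langle u,v\rangle=\sum_i u_iv_i$ on $\mathbb F^D$.

**Theorem 4 (rank bound).** *Let $\mathcal U_x,\mathcal V_y$ be subspaces of $\mathbb F^D$, and let $\rho(x,y)$ be the rank of $\langle\cdot,\cdot\rangle$ restricted to $\mathcal U_x\times\mathcal V_y$. Suppose there are vectors $u_z,v_z$ such that*

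$$
u_z\in\mathcal U_x,\quad v_z\in\mathcal V_y,\quad \langle u_z,v_z\rangle\ne0\qquad\text{whenever }P(x,y,z)>0. \tag{3}
$$

*Then, for all positive functions $f$ on $\mathcal X$ and $g$ on $\mathcal Y$,*

$$
S(P)\le \mathbb E\log\frac{P(X,Y)}{f(X)g(Y)}+\log\sum_{x,y}f(x)g(y)\rho(x,y). \tag{4}
$$

Each converse is stable under tensor products within its own class. We will bound $S(Q)$ using real matrices and $S(P)$ using a finite field. Neither argument then controls $P\otimes Q$, and a simple protocol extracts a much longer key from it.

### Origins of the ideas

Playing two incompatible algebraic bounds against each other is the method of Haemers [14] and Alon [15] for the Shannon capacity of graphs; see also [16]. Our sign vectors come from the Frankl–Wilson method [17]. Comparing two pairs that Eve confuses with the two crossed pairs is the idea behind the criterion of [7]. The random ordering in Lemma 7 adapts the Caro–Wei proof of Turán's theorem.

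Theorem 3 was prompted by recent quantum results on zero-key states built from two PPT maps; see [18] and the earlier construction cited there. Our proofs do not use those results.

## 2. Preliminaries

In a protocol on $n$ samples, Alice holds $(X^n,R_A)$ and Bob holds $(Y^n,R_B)$. The private random variables $R_A,R_B$ are independent of each other and of the samples. The parties exchange finitely many messages from finite alphabets. Each message is a function of the sender's data and the earlier messages.

Let $F$ be the transcript. Alice and Bob compute keys $K,L\in\mathcal K$ from their data and $F$. As in [2,3], a rate $R$ is *achievable* if, for every $\delta>0$ and all large $n$, some protocol satisfies

$$
\Pr[K\ne L]<\delta,\quad I(K;Z^nF)<n\delta,\quad H(K)>n(R-\delta),\quad \log|\mathcal K|<H(K)+n\delta .
$$

The supremum of the achievable rates is $S(P)$. Grouping samples gives $S(P^{\otimes m})=mS(P)$. The capacity $C(W)$ is defined in the same way, with channel uses interleaved with the discussion. Alice's inputs may depend on her randomness and on earlier messages.

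For given message alphabets there are finitely many deterministic strategies, so we may take $R_A,R_B$ to be finite. A protocol is then a deterministic protocol on one sample of the *extended source* $\big((X^n,R_A),(Y^n,R_B),Z^n\big)$.

We use three standard facts.

**(F1) Rectangles.** In a deterministic protocol, if the inputs $(x,y)$ and $(x',y')$ give the same transcript, then so do $(x,y')$ and $(x',y)$. This follows by induction on the messages.

**(F2) Converse criterion.** If every protocol on $n$ samples satisfies

$$
H(K|Z^nF)\le n\gamma+H(K|L)+H(L|K),
$$

then $S(P)\le\gamma$. Indeed, Fano's inequality gives $H(K)-n\delta\le n\gamma+2+2\delta(H(K)+n\delta)$. Let $n\to\infty$ and then $\delta\to0$.

**(F3) One-way achievability** [1,2]. If $K$ is a function of $X$, then $S(P)\ge H(K|Z)-H(K|Y)$.

## 3. Proof of the matrix criterion

Call matrices satisfying (2) a *matrix model*. The existence of a matrix model is preserved by three operations.

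- **Products of sources.** Take Kronecker products of the matrices.
- **Private randomness.** Put $A_{(x,r)}=\Pr[R_A=r]\,A_x$, and similarly for Bob.
- **Local reweighting.** If $P$ is replaced by a law proportional to $f(x)g(y)P(x,y,z)$ with $f,g\ge0$, rescale $A_x$ and $B_y$ accordingly and keep $E_z$.

**Lemma 5.** *If $P$ has a matrix model, then every real function $\varphi$ on $\mathcal X$ satisfies*

$$
\mathbb E\big[\mathbb E[\varphi(X)|Y]^2\big]\le \mathbb E\big[\mathbb E[\varphi(X)|Z]^2\big].
$$

*Proof.* Put $A=\sum_xA_x$, $B=\sum_yB_y$ and $A_\varphi=\sum_x\varphi(x)A_x$. The range of each $A_x$ lies in the range of $A$. So there is a matrix $G$ with $AG=A_\varphi$, and by transposition $G^TA=A_\varphi$. Set

$$
\tau=\operatorname{tr}(G^TAGB)\ge0 .
$$

For positive semidefinite $C_1,C_2$, the Cauchy–Schwarz inequality for $C_1^{1/2}GC_2^{1/2}$ and $C_1^{1/2}C_2^{1/2}$ gives

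$$
\big(\operatorname{tr}(G^TC_1C_2)\big)^2\le \operatorname{tr}(G^TC_1GC_2)\,\operatorname{tr}(C_1C_2). \tag{5}
$$

We have $P(y)=\operatorname{tr}(AB_y)$ and $P(y)\,\mathbb E[\varphi(X)|Y=y]=\operatorname{tr}(G^TAB_y)$. Hence (5) gives

$$
\mathbb E\big[\mathbb E[\varphi(X)|Y]^2\big]\le\sum_y\operatorname{tr}(G^TAGB_y)=\tau .
$$

Now define Eve's estimator $\eta(z)=\operatorname{tr}(G^TE_z)$. If $\operatorname{tr}(A_xB_y)=0$, then $A_x^{1/2}B_y^{1/2}=0$ and so $A_xB_y=0$. Thus (2) implies $\sum_zP(x,y,z)E_z=A_xB_y$ for all $x,y$. Therefore

$$
\mathbb E[\varphi(X)\eta(Z)]=\operatorname{tr}(G^TA_\varphi B)=\tau .
$$

By (2) and (5),

$$
\mathbb E[\eta(Z)^2]=\sum_{P(x,y)>0}\frac{\big(\operatorname{tr}(G^TA_xB_y)\big)^2}{\operatorname{tr}(A_xB_y)}\le\sum_{x,y}\operatorname{tr}(G^TA_xGB_y)=\tau .
$$

Cauchy–Schwarz now gives $\tau^2\le\tau\,\mathbb E\big[\mathbb E[\varphi(X)|Z]^2\big]$. Hence $\tau\le\mathbb E\big[\mathbb E[\varphi(X)|Z]^2\big]$. ∎

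The next step is a known characterization of the less noisy order [19]. We include the short argument.

**Lemma 6.** *If $P$ has a matrix model and $K$ is a function of $X$, then $H(K|Z)\le H(K|Y)$.*

*Proof.* Discard the letters $x$ of probability zero. Fix the channel $P(y,z|x)$, and let $\Delta(\mu)=H(Z)-H(Y)$ when $X$ has law $\mu$. Every $\mu$ gives a local reweighting of $P$, so Lemma 5 applies to it.

Let $\mu$ be strictly positive and let $\mathbb E_\mu\varphi=0$. Then

$$
\frac{d^2}{ds^2}\Delta\big(\mu(1+s\varphi)\big)\Big|_{s=0}
=(\log e)\Big(\mathbb E_\mu\big[\mathbb E_\mu[\varphi|Y]^2\big]-\mathbb E_\mu\big[\mathbb E_\mu[\varphi|Z]^2\big]\Big)\le0 .
$$

By continuity, $\Delta$ is concave on the whole simplex. Jensen's inequality gives $H(Z)-H(Y)\ge H(Z|K)-H(Y|K)$, that is, $I(K;Z)\ge I(K;Y)$. ∎

*Proof of Theorem 3.* The extended source of any protocol has a matrix model. By (F1), conditioning on a value of $F$ is a local reweighting. Given that value, $K$ is a function of Alice's data. Applying Lemma 6 and averaging over $F$ gives

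$$
H(K|Z^nF)\le H(K|Y^nR_BF)\le H(K|L).
$$

Now apply (F2) with $\gamma=0$. ∎

## 4. Proof of the rank bound

Call a quadruple $(x,y,x',y')$ *good* if there are vectors

$$
u\in\mathcal U_x\cap\mathcal U_{x'},\qquad v\in\mathcal V_y\cap\mathcal V_{y'},\qquad \langle u,v\rangle\ne0 .
$$

For a good quadruple, $\rho(x,y')\ge1$ and $\rho(x',y)\ge1$. By (3), any two pairs $(x,y)$ and $(x',y')$ that are possible under the same $z$ form a good quadruple.

**Lemma 7 (crossing lemma).** *Given a probability law on good quadruples, there is another such law, with the same $(X,Y)$-marginal and the same $(X',Y')$-marginal, under which*

$$
H(XY)+H(X'Y')\le H(XY')+H(X'Y)+\mathbb E\log\rho(X,Y')+\mathbb E\log\rho(X',Y). \tag{6}
$$

*Proof.* Among laws on good quadruples with the two prescribed marginals, choose one of maximum entropy. Every law satisfies the identity

$$
\begin{aligned}
&H(XY)+H(X'Y')+I(X';Y'|XY)+I(X;Y|X'Y')\\
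&\qquad=H(XY')+H(X'Y)+I(X';Y|XY')+I(X;Y'|X'Y).
\end{aligned}
$$

Indeed, both sides equal the sum of the four three-variable entropies minus $2H(XYX'Y')$. It therefore suffices to prove

$$
I(X';Y\mid X=x,Y'=y')\le\log\rho(x,y') \tag{7}
$$

for every $(x,y')$ of positive probability. The corresponding bound on $I(X;Y'|X'Y)$ follows by exchanging primed and unprimed variables.

Fix such a pair $(x,y')$. Let $\sigma(x',y)$ be the conditional law of $(X',Y)$, and let $\alpha,\beta$ be its marginals. Consider two bipartite graphs between $\operatorname{supp}\alpha$ and $\operatorname{supp}\beta$:

$$
\mathcal G=\{(x',y):(x,y,x',y')\text{ is good}\},\qquad \mathcal E=\operatorname{supp}\sigma\subseteq\mathcal G .
$$

Replacing $\sigma$ by another coupling of $\alpha$ and $\beta$ supported on $\mathcal G$ preserves both prescribed marginals. So $\sigma$ has maximum entropy among these couplings. This has two consequences.

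**(a)** *There are positive functions $p,q$ with $\sigma(x',y)=p(x')q(y)$ on $\mathcal E$.*

By first-order optimality, $\log\sigma$ is orthogonal to every signed measure on $\mathcal E$ with zero marginals. It is therefore the sum of a function of $x'$ and a function of $y$.

**(b)** *Let $(x'_1,y_1),\dots,(x'_k,y_k)$ be a matching in $\mathcal E$, with $k\ge2$. If all the pairs $(x'_i,y_{i+1})$, with indices modulo $k$, lie in $\mathcal G$, then they all lie in $\mathcal E$.*

Otherwise, move a small mass $\theta$ from each $(x'_i,y_i)$ to $(x'_i,y_{i+1})$. The marginals are unchanged, and the entropy increases by at least $\theta\log(1/\theta)-O(\theta)>0$.

Now give the vertices independent exponential clocks, with rates $p(x')$ and $q(y)$. *Select* an edge $(x',y)\in\mathcal E$ if $y$ rings first among the $\mathcal E$-neighbours of $x'$, and $x'$ rings first among the $\mathcal E$-neighbours of $y$.

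These two events involve clocks on opposite sides of the graph, so they are independent. By (a), their probabilities are $\sigma(x',y)/\alpha(x')$ and $\sigma(x',y)/\beta(y)$. Hence

$$
\mathbb E[\text{number of selected edges}]=\sum_{(x',y)\in\mathcal E}\frac{\sigma(x',y)^2}{\alpha(x')\beta(y)}. \tag{8}
$$

The selected edges form a matching $(x'_1,y_1),\dots,(x'_k,y_k)$. We claim that $k\le\rho(x,y')$.

For $i\ne j$, draw an arc $i\to j$ if $(x'_i,y_j)\in\mathcal G$. This digraph has no directed cycle. By (b), every arc $i\to j$ of a cycle would have $(x'_i,y_j)\in\mathcal E$. Then $y_i$ would ring before $y_j$ all the way around the cycle, which is impossible.

Choose $u_i\in\mathcal U_x\cap\mathcal U_{x'_i}$ and $v_i\in\mathcal V_{y_i}\cap\mathcal V_{y'}$ with $\langle u_i,v_i\rangle\ne0$. If $i\neq j$ and $\langle u_i,v_j\rangle\ne0$, then $(x,y_j,x'_i,y')$ is good, so $i\to j$. After a topological ordering, the matrix $(\langle u_i,v_j\rangle)_{i,j}$ is therefore triangular with nonzero diagonal. All $u_i$ lie in $\mathcal U_x$ and all $v_j$ lie in $\mathcal V_{y'}$, so $k\le\rho(x,y')$.

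Jensen's inequality and (8) now give

$$
\sum_{\mathcal E}\sigma\log\frac{\sigma}{\alpha\beta}\le\log\sum_{\mathcal E}\frac{\sigma^2}{\alpha\beta}\le\log\rho(x,y').
$$

This is (7). ∎

*Proof of Theorem 4.* Let $\gamma$ be the right side of (4). We first show that every deterministic protocol on one sample satisfies

$$
H(K|ZF)\le\gamma+H(K|L)+H(L|K). \tag{9}
$$

Let $(X',Y')$ be a conditionally independent copy of $(X,Y)$ given $(Z,F)$. It produces the same transcript $F$. Call its keys $K',L'$, and put

$$
T=(F,K,L,K',L').
$$

The quadruple $(X,Y,X',Y')$ is almost surely good. Apply Lemma 7 to its conditional law given each value of $T$. This produces a new joint law with the same $(T,X,Y)$-marginal and the same $(T,X',Y')$-marginal. Under the new law,

$$
H(XY|T)+H(X'Y'|T)\le H(XY'|T)+H(X'Y|T)+\mathbb E\log\rho(X,Y')+\mathbb E\log\rho(X',Y). \tag{10}
$$

Both $(X,Y)$ and $(X',Y')$ still produce the transcript $F$. By (F1), so does $(X,Y')$, and its keys are $K$ and $L'$. Thus $(F,K,L')$ is a function of $(X,Y')$, and

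$$
H(XY'|T)\le H(XY')-H(FKL').
$$

Since $Y'$ has the same law as $Y$, nonnegativity of relative entropy gives

$$
H(XY')+\mathbb E\log\rho(X,Y')\le\log\sum_{x,y}f(x)g(y)\rho(x,y)-\mathbb E\log\big(f(X)g(Y)\big)=\gamma+H(XY).
$$

The same two estimates hold for $(X',Y)$. Substituting them in (10),

$$
H(XY|T)+H(X'Y'|T)+H(FKL')+H(FK'L)\le2\gamma+2H(XY).
$$

Every term here has the same value under the original law, to which we now return. That law is symmetric in the two copies, so

$$
\gamma\ge H(FKL')-I(XY;T)=H(T|XY)-H(T|FKL').
$$

Conditional independence gives

$$
H(T|XY)\ge H(K'|XYZ)=H(K'|ZF)=H(K|ZF).
$$

Also $H(T|FKL')\le H(L|K)+H(K'|L')=H(L|K)+H(K|L)$. This proves (9).

For a general protocol, apply (9) to the extended source, using

$$
\mathcal U_{(x^n,r)}=\bigotimes_i\mathcal U_{x_i},\qquad u_{z^n}=\bigotimes_iu_{z_i},\qquad f(x^n,r)=\Pr[R_A=r]\prod_if(x_i),
$$

and the analogous choices of $\mathcal V$, $v$ and $g$. Condition (3) is preserved and ranks multiply, so $\gamma$ is replaced by $n\gamma$. Now (F2) completes the proof. ∎

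## 5. Proof of Theorem 1

### 5.1 Label sources

All our examples have the following form. Fix a finite set $\Lambda$ of labels and a blank symbol $*$. Alice and Bob receive symbols in $\Lambda\cup\{*\}$, with probability proportional to a weight $w(x,y)$. Eve sees $Z=\zeta(X,Y)$, where

$$
\zeta(a,*)=\zeta(*,a)=a\quad(a\in\Lambda),\qquad \zeta(x,y)=(x,y)\ \text{ otherwise}.
$$

So when exactly one party holds a label, Eve sees the label but not its owner. In every other case she sees everything. We call this a *label source*.

Let $p$ be an odd prime and put $d=4p$. Take

$$
\Lambda=\{a\in\{\pm1\}^d:\ a_1=1\text{ and }a\text{ has an even number of entries }-1\},\qquad N=|\Lambda|=2^{d-2}.
$$

Let $M(a,b)=1$ if $a=b$ or $a\cdot b=0$, and $M(a,b)=0$ otherwise. Define label sources $P_d$ and $Q_d$ by the following weights.

| | $(a,b)$ | $(a,*)$ or $(*,a)$ | $(*,*)$ |
|---|---|---|---|
| $w_P$ | $M(a,b)$ | $3/N$ | $0$ |
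| $w_Q$ | $(a\cdot b)^2/d^2$ | $N$ | $N^2d$ |

Let $\Sigma_P$ and $\Sigma_Q$ be the total weights. Then $\Sigma_P\ge N$ and $\Sigma_Q\le(d+3)N^2$.

### 5.2 The source $Q_d$ has zero capacity

Take $A_a=B_a=aa^T/d$ and $A_*=B_*=NI_d$. Then $\operatorname{tr}(A_xB_y)=w_Q(x,y)$. Also $A_aB_*=A_*B_a$, so $A_xB_y$ is a function of $\zeta(x,y)$. Dividing each $A_x$ by $\Sigma_Q$ gives a matrix model. By Theorem 3,

$$
S(Q_d)=0. \tag{11}
$$

### 5.3 The source $P_d$ has small capacity

The Hamming distance between two labels is even and less than $d$. So $a\cdot b$ is a multiple of 4 in $(-d,d]$, and it is divisible by $p$ exactly when it equals $0$ or $d$. By Fermat's little theorem,

$$
M(a,b)\equiv1-(a\cdot b)^{p-1}\pmod p .
$$

Since $a_i^2=1$, each column of $M$ is, modulo $p$, a linear combination of multilinear monomials in $a$ of degree less than $p$. The rank $r$ of $M$ over $\mathbb F_p$ therefore satisfies

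$$
r\le\sum_{i<p}\binom di\le2^{d\,h(1/4)}, \tag{12}
$$

where $h$ is the binary entropy function and $h(1/4)<0.82$.

Factor $M(a,b)=\langle u_a,v_b\rangle$ with $u_a,v_b\in\mathbb F_p^r$, and put

$$
\mathcal U_a=\operatorname{span}(u_a),\qquad\mathcal V_b=\operatorname{span}(v_b),\qquad\mathcal U_*=\mathcal V_*=\mathbb F_p^r .
$$

Condition (3) holds. For $z=(a,b)$ use the vectors $u_a,v_b$. For $z=a$ use $u_a,v_a$, whose pairing is $M(a,a)=1$. The ranks are

$$
\rho(a,b)=M(a,b),\qquad\rho(a,*)=\rho(*,a)=1,\qquad\rho(*,*)=r .
$$

Choose $f=g=1$ on $\Lambda$ and $f(*)=g(*)=3/N$. On the support of $P_d$ we have $P_d(x,y)=f(x)g(y)/\Sigma_P$. Moreover $f(x)g(y)\rho(x,y)=w_P(x,y)$ except at $(*,*)$, where it equals $9r/N^2$. Theorem 4 and the inequality $9\log e<13$ give

$$
S(P_d)\le\log\Big(1+\frac{9r}{N^2\Sigma_P}\Big)\le s_d:=\frac{13\,r}{N^2\Sigma_P}. \tag{13}
$$

### 5.4 The product has much larger capacity

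For each sample of $P_d\otimes Q_d$, Alice announces whether her two symbols are equal, and Bob does the same. They accept the sample if both say yes.

On acceptance, let $X$ be Alice's common symbol and $Y$ be Bob's. The pair $(x,y)$ has weight $w_P(x,y)w_Q(x,y)$. For distinct labels $a,b$ this product vanishes, because $w_P(a,b)\ne0$ forces $a\cdot b=0$. The only nonzero weights are

$$
(a,a):1,\qquad(a,*):3,\qquad(*,a):3\qquad(a\in\Lambda).
$$

The acceptance probability is thus $7N/(\Sigma_P\Sigma_Q)$. On acceptance, both of Eve's observations equal $\zeta(X,Y)$.

Let $K=1$ if the sample is accepted and $X=*$, and let $K=0$ otherwise. Eve cannot distinguish $(a,*)$ from $(*,a)$, while Bob is uncertain about $K$ only when he holds a label. So

$$
H(K|Z,\text{accept})=\tfrac67,\qquad H(K|Y,\text{accept})=\tfrac47\,h(\tfrac14)\le\tfrac47 .
$$

Apply (F3) to the source in which all three parties also know the announcements. This gives

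$$
S(P_d\otimes Q_d)\ge\frac{2N}{\Sigma_P\Sigma_Q}\ge\Gamma_d\,s_d,\qquad\text{where }\ \Gamma_d:=\frac{2N}{13(d+3)r}. \tag{14}
$$

By (12),

$$
\Gamma_d\ge\frac{2^{0.18\,d}}{26(d+3)}\longrightarrow\infty .
$$

Also $s_d\to0$, since $r\le N\le\Sigma_P$.

Given $\varepsilon>0$, choose $p$ so large that $s_d\le\varepsilon$ and $\Gamma_d\ge2/\varepsilon^2$. Put $m=\lfloor\varepsilon/s_d\rfloor$, so that $\varepsilon/2\le ms_d\le\varepsilon$. For $P=P_d^{\otimes m}$ and $Q=Q_d^{\otimes m}$, the bounds (11), (13) and (14) give

$$
S(Q)=0,\qquad S(P)\le\varepsilon,\qquad S(P\otimes Q)\ge\Gamma_d\,\varepsilon/2\ge1/\varepsilon .
$$

### 5.5 Channels

Given any source $P$, identify $\mathcal X$ with a finite abelian group. Define a channel $W_P$ as follows. On input $t\in\mathcal X$ it draws $(X,Y,Z)\sim P$, gives $(t+X,Y)$ to Bob, and gives $(t+X,Z)$ to Eve. We claim that $C(W_P)=S(P)$.

A fresh sample of $P$ simulates one channel use: Alice announces $t+X$ and otherwise ignores $X$. Hence $C(W_P)\le S(P)$.

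Conversely, let Alice choose $t$ uniformly, and let Bob announce $t+X$. This announcement is independent of $(X,Y,Z)$, and it lets Alice recover $X$. So one channel use simulates one sample, and $C(W_P)\ge S(P)$.

With the product group, $W_P\otimes W_Q=W_{P\otimes Q}$. The statement for channels therefore follows from the statement for sources. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

Take $\Lambda=\{0,\dots,5\}$, with indices read modulo 6, and let $q_k=(\cos\frac{k\pi}6,\sin\frac{k\pi}6)^T$. Let $Q_0$ be the label source with weights

$$
w(k,l)=\cos^2\frac{(k-l)\pi}6,\qquad w(k,*)=w(*,k)=1,\qquad w(*,*)=2 .
$$

The matrices $A_k=B_k=q_kq_k^T$ and $A_*=B_*=I_2$ give a matrix model after normalization. So $S(Q_0^{\otimes m})=0$ for all $m$.

For the lower bound on $\Psi$, define for any source

$$
\hat\Psi=\inf_J\big\{I(X;Y|J)+I(XY;J|Z)\big\}.
$$

We need three properties of this quantity, all noted in [8]. We include the proofs.

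1. *If $Z$ is a function of $(X,Y)$, then $\Psi\ge\hat\Psi$.* Take $U=(X,Y)$ and $V=Z$ in (1).

2. *The infimum is attained by a finite $J$.* The objective equals $H(XY|Z)$ plus the average over $j$ of the continuous function $I(X;Y)-H(XY|Z)$, evaluated at the conditional law given $J=j$. Carathéodory's theorem and compactness apply.

3. *$\hat\Psi(Q_0^{\otimes m})\ge m\hat\Psi(Q_0)$.* Given $J$, put $J_i=(J,X^{i-1},Y^{i-1})$. The chain rule and the independence of the samples give

$$
I(X^m;Y^m|J)\ge\sum_iI(X_i;Y_i|J_i),\qquad I(X^mY^m;J|Z^m)\ge\sum_iI(X_iY_i;J_i|Z_i).
$$

It remains to show that $c:=\hat\Psi(Q_0)$ is positive. The obstruction is of the same kind as in Spekkens' proof of preparation contextuality [20], which uses the same six vectors.

Suppose $c=0$. Then there is a channel $\kappa(j|z)$ whose output makes $X$ and $Y$ conditionally independent. That is,

$$
w(x,y)\,\kappa(j|\zeta(x,y))=f_j(x)g_j(y)
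$$

for some nonnegative functions $f_j,g_j$. Put $\pi_j=\kappa(j|\zeta(*,*))$. Then $2\pi_j=f_j(*)g_j(*)$ and $\kappa(j|k)=f_j(k)g_j(*)=f_j(*)g_j(k)$. Therefore

$$
\kappa(j|k)\,\kappa(j|l)=2\pi_j\,f_j(k)g_j(l). \tag{15}
$$

In particular, $\kappa(j|k)=0$ whenever $\pi_j=0$. Draw $j$ from $\pi$ and define the nonnegative random variables $\xi_k=\kappa(j|k)/\pi_j$. By (15),

$$
\mathbb E\xi_k=1,\qquad\mathbb E[\xi_k\xi_l]\le2w(k,l).
$$

Since $w(k,k+3)=0$, we have $\xi_k\xi_{k+3}=0$ almost surely. The sum $\xi_k+\xi_{k+3}$ has mean 2 and second moment at most 4, so it equals 2 almost surely. Hence every $\xi_k$ takes values in $\{0,2\}$.

On the other hand, $\xi_0+\xi_2+\xi_4$ has mean 3 and second moment at most $3\cdot2+6\cdot\frac12=9$. So it equals 3 almost surely. A sum of even integers cannot equal 3, and therefore $c>0$. ∎

## 7. Concluding remarks

**Sources satisfying (LN) never activate.** Suppose $Q$ satisfies (LN) with a variable $J$, and let $P$ be any source. In $P\otimes Q$, Eve's observation $(Z_P,Z_Q)$ is less noisy than $(Z_P,J)$, as one sees by conditioning on $Z_P$. Replacing the former by the latter cannot decrease the key capacity [6,7]. But Alice and Bob can produce $(X_Q,Y_Q,J)$ themselves, by announcing $J$ and sampling locally. Hence $S(P\otimes Q)=S(P)$.

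In particular, the main example of [10] cannot play the role of $Q$ in Theorem 1. Also, a finite source with zero intrinsic information satisfies (LN), because the infimum defining that quantity is attained [21]. So our $Q$ has positive intrinsic information, and it is an instance of bound information.

**What remains open.** Theorem 1 makes $S(P)$ arbitrarily small but does not make it zero. We do not know whether two sources, both of capacity exactly zero, can have positive capacity together. We also do not settle whether (1) is tight for the particular XOR source proposed in [8].
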